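# Expansive Hénon maps and the boundary of hyperbolicity in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex Hénon map is expansive on its Julia set $J$ if and only if it is hyperbolic away from finitely many semi-parabolic cycles. No smallness of the Jacobian is assumed. Under the weaker hypothesis of continuum-wise expansiveness, we show that saddle points are dense in $J$ and that only finitely many Fatou components meet the set of bounded orbits. In any holomorphic one-parameter family through such a map, $J$ varies continuously along all but finitely many rays, whatever the multiplicities of the semi-parabolic cycles. Every expansive Hénon map is a limit of hyperbolic ones of the same degree and Jacobian.

**Contents.** 1. Introduction. 2. Fatou components and continua in the Julia set. 3. Local dynamics near a perturbed semi-parabolic point. 4. Global analysis of the Julia set. 5. Continuity and hyperbolicity.

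## 1. Introduction

A rational map is expansive on its Julia set exactly when that set contains no critical point [DU]. Such a map is hyperbolic, or fails to be so only because of finitely many parabolic cycles. In the second case the Julia set is discontinuous in the parameter, but it converges under suitable radial perturbations [Mc].

Radu and Tanase [RT1, RT2] found two-dimensional counterparts among quadratic Hénon maps with a semi-parabolic fixed point and small Jacobian. These maps are limits of hyperbolic maps, the Julia sets converge, and the dynamics on the Julia set is conjugate to that of a hyperbolic map. The proofs compare the Hénon map with a polynomial in one variable. In this paper we determine all Hénon maps that are expansive on the Julia set, and we prove perturbation theorems for all of them.

A *Hénon map* $f$ is a finite composition of maps $(x,y)\mapsto(p_i(x)+a_iy,\,x)$, with $a_i\ne0$ and $p_i$ monic of degree $d_i\ge2$. It has degree $d=\prod d_i$ and constant Jacobian $b$. Passing to the inverse if necessary, **we assume throughout that $|b|\le1$**.

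Let $K^\pm$ be the sets of points with bounded forward and backward orbits. Put $J^\pm=\partial K^\pm$, $K=K^+\cap K^-$ and $J=J^+\cap J^-$, and let $J^*\subset J$ be the closure of the saddle periodic points. The map is *hyperbolic* if $J$ is a hyperbolic set. By a *Fatou component* we mean a component of $\operatorname{int}K^+$. A periodic point is *semi-parabolic* if one multiplier is a root of unity and the other has modulus less than $1$. The set $\mathcal P$ of such points is contained in $J$, and it is empty if $|b|=1$.

For $X\subset K$ write
$$\|X\|=\sup_{n\in\mathbb Z}\operatorname{diam}f^n(X).$$
The map is *expansive on $J$* if there is $c>0$ such that every nonempty $X\subset J$ with $\|X\|\le c$ is a point. It is *continuum-wise expansive on $J$* if this holds for all continua $X$ [Ka].

**Theorem 1.1 (Expansiveness).** *A Hénon map is expansive on $J$ if and only if the following three conditions hold:*

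- *(a) $\mathcal P$ is finite;*
- *(b) there is a dominated splitting $E^s\oplus E^c$ over $J$;*
- *(c) $\|Df^{-n}|_{E^c}\|\to0$ as $n\to\infty$, uniformly on compact subsets of $J\setminus\mathcal P$.*

*In particular, a Hénon map is hyperbolic if and only if it is expansive on $J$ and has no semi-parabolic cycle.*

So a Hénon map can fail to be hyperbolic in only two ways. Either it has a semi-parabolic cycle, or $J$ contains distinct orbits that stay arbitrarily close for all time.

Bedford and Dujardin [BD] proved that hyperbolicity is preserved by a topological conjugacy defined on a *neighborhood* of $J^*$, provided the second map is dissipative or the conjugacy is Hölder. They raised the problem of finding a purely topological criterion for hyperbolicity. They also observed that a conjugacy on $J$ alone is not enough, because of the examples of Radu and Tanase. Theorem 1.1 gives a criterion, and shows that semi-parabolic cycles are the only obstruction.

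**Corollary 1.2.** *If $f|_J$ is topologically conjugate to a hyperbolic Hénon map on its Julia set, then $f$ is hyperbolic or has a semi-parabolic cycle. If $f|_J$ is conjugate to a subshift, then $f$ is hyperbolic.*

The proof of Theorem 1.1 requires a description of the Fatou set. Most of it holds under the weaker hypothesis, which involves no transversality.

**Theorem 1.3 (Fatou components).** *Let $f$ be continuum-wise expansive on $J$. Then $J=J^*$. Only finitely many Fatou components meet $K$, and each of them belongs to the basin of an attracting or semi-parabolic cycle. If $f$ is expansive on $J$, there are no other Fatou components.*

The closest earlier result is due to Lyubich and Peters [LP2]. They obtain $J=J^*$ and this description of the Fatou set by assuming a dominated splitting on $J$ and $|b|<d^{-2}$. Here there is no such bound on $b$, and in Theorem 1.1 the splitting is a conclusion.

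Now let $(f_t)_{t\in\mathbb D}$ be a holomorphic family of Hénon maps with fixed degrees $d_i$ and $f_0=f$. We write $J_t$ and $J^+_t$ for the Julia sets of $f_t$.

**Theorem 1.4 (Continuity).** *Let $f$ be continuum-wise expansive on $J$. Then $J_t\to J$ in the Hausdorff topology as $t\to0$ along any ray, with finitely many exceptions. If $f$ is expansive on $J$, then also $J_t^+\to J^+$ along these rays, in the one-point compactification of $\mathbb C^2$.*

Exceptions must be allowed because of semi-parabolic implosion [BSU]. Choose $m$ such that every point of $\mathcal P$ is a fixed point of $f^m$ with a multiplier equal to $1$. We say that the family *unfolds* $\mathcal P$ if the fixed points of $f_t^m$ near $\mathcal P$ are simple for small $t\neq0$.

**Theorem 1.5 (Hyperbolicity).** *Let $f$ be expansive on $J$, and suppose that the family unfolds $\mathcal P$. On every ray, with finitely many exceptions, $f_t$ is hyperbolic for all small $t\ne0$.*

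**Corollary 1.6.** *Every Hénon map that is expansive on $J$ is a limit of hyperbolic Hénon maps with the same degrees and the same Jacobian, along which $J$ and $J^+$ converge.*

The corresponding theorems in [RT2] concern one semi-parabolic fixed point of a quadratic map with small Jacobian. In [LP2] the approximating hyperbolic maps are only Hénon-like.

Our hypotheses are on $J$, and we do not know whether it is enough to impose them on $J^*$. For maps that are only continuum-wise expansive, we do not exclude wandering components disjoint from $K$.

The main step, in Section 4, is to study the *difference* of the parametrizations of an unstable and a stable manifold. Expansiveness forces this map to be proper of degree one over a ball of fixed size, and the Schwarz lemma then gives uniform estimates. Two other ideas are borrowed. Taking limits of continua whose iterates stay small goes back to Mañé [Ma] and Kato [Ka]. Ruling out implosion through the residues of a polynomial vector field comes from one-variable work of Douady, Estrada and Sentenac, and of Buff and Tan Lei [BT].

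## 2. Fatou components and continua in the Julia set

### 2.1. Background

All hypotheses and conclusions above are unchanged when $f$ is replaced by an iterate. We may therefore fix a saddle *fixed* point $p$. We use the following facts.

**(F1)** [FM, BS1] The Green functions $G^\pm$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. Forward orbits starting in a bounded subset of $K^+$ are uniformly bounded and accumulate only on the compact set $K$. The same holds for backward orbits in $K^-$, and the bounds are locally uniform in families. Each iterate of $f$ has finitely many fixed points. If $|b|<1$, then $K^-=J^-$. If $|b|=1$, then $\operatorname{int}K^+=\operatorname{int}K^-=\operatorname{int}K$. In both cases $K\setminus\operatorname{int}K^+=J$.

**(F2)** [BS2; BLS, §9] The manifolds $W^u(p)$ and $W^s(p)$ are the images of injective holomorphic immersions $\psi^u,\psi^s:\mathbb C\to\mathbb C^2$ which linearize $f$. They are dense subsets of $J^-$ and $J^+$ respectively. The closure of $W^u(p)\cap W^s(p)$ is $J^*$, and there are transverse homoclinic points. A *path in $W^u(p)$* means the image under $\psi^u$ of a path in $\mathbb C$, and similarly for $W^s(p)$.

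**(F3)** [BS2] Let $|b|<1$, and let $\Omega$ be a Fatou component of period $m$ in which some orbit accumulates. Either $\Omega$ belongs to an attracting basin, or it contains a closed submanifold $\Sigma\subset K$, a disk or an annulus, on which $f^m$ is an irrational rotation. If $|b|=1$, every Fatou component $\Omega$ is periodic, and the iterates preserving it have compact closure in the Lie group $\operatorname{Aut}(\Omega)$.

**(F4)** [U, Ha] A forward orbit that stays close to a semi-parabolic cycle converges to it. The orbits that converge exponentially fast fill the strong stable manifolds $W^{ss}$ of the cycle, which are copies of $\mathbb C$ in $J^+$. The other convergent orbits fill a nonempty open set, the *basin*, where the convergence is locally uniform. The basin is a finite union of Fatou components, each biholomorphic to $\mathbb C^2$.

**(F5)** [LRT, Corollary C.1] Suppose that $|b|<1$ and that a cycle has an irrationally indifferent multiplier. Either it lies in $\operatorname{int}K^+$, or only the points of its strong stable manifolds converge to it.

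In the rest of this section, $f$ is continuum-wise expansive on $J$ with constant $c$.

If $\varphi$ is a holomorphic map from a complex manifold into $K$, then the maps $f^n\circ\varphi$, $n\in\mathbb Z$, are uniformly bounded, hence equicontinuous. So for a path $\gamma$ in the domain of $\varphi$, the number $\|\varphi\circ\gamma([0,s])\|$ depends continuously on $s$. Also, the image of a small closed disk satisfies $\|\cdot\|\le c$. Consequently **every holomorphic map from a disk into $J$ is constant**.

### 2.2. Periodic components

**Lemma 2.1.** *If $|b|=1$, there is no Fatou component. If $|b|<1$, every periodic Fatou component belongs to the basin of an attracting or semi-parabolic cycle.*

**Proof.** We first exclude rotations. Let $\Sigma$ be as in (F3) when $|b|<1$, and let $\Sigma=\Omega$ when $|b|=1$. For a suitable $m$, the restriction $g$ of $f^m$ to $\Sigma$ lies in a compact connected Lie group $\mathcal G$ of automorphisms of $\Sigma$.

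The map $g-\mathrm{id}$ is not identically zero. By the maximum principle there are $0<\varepsilon\le c$ and points $z_j$, leaving every compact subset of $\Sigma$, with $|g(z_j)-z_j|\ge\varepsilon$. Since $\mathcal G$ is compact, the orbits $\mathcal Gz_j$ also leave every compact subset of $\Sigma$.

Shorten a path from $z_j$ to $g(z_j)$ in $\mathcal Gz_j$ until $\|\cdot\|=\varepsilon$. Let $X_j$ be an iterate of it of diameter at least $\varepsilon/2$. A Hausdorff limit $X$ of the $X_j$ is a nontrivial continuum with $\|X\|\le c$. It lies in $K$ and in the boundary of an iterate of $\Omega$, hence in $J$. This is a contradiction.

Now let $|b|<1$, and let $\Omega$ be a component of period $m$ in which no orbit accumulates. As in [LP1], consider the limit maps of $(f^{mn}|_\Omega)_{n\ge0}$. Their images lie in $\partial\Omega\cap K\subset J$, so they are constant. Comparing $z$ and $f^m(z)$ shows that each constant is a fixed point of $f^m$. There are finitely many of these, and $|f^{m(n+1)}(z)-f^{mn}(z)|\to0$. Hence $f^{mn}$ converges on $\Omega$ to a single point $q\in J$.

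The point $q$ is not attracting. It attracts an open set, so it is not a saddle, and by (F5) it is not irrationally indifferent. Thus $q$ is semi-parabolic, and $\Omega$ lies in its basin by (F4). $\square$

### 2.3. Finiteness

**Lemma 2.2.** *Let $|b|<1$, and let $\Omega$ be a Fatou component meeting $K$. Then $\partial\Omega$ contains a nontrivial continuum of $J$. Moreover, for every $n_0$ there is a path $\alpha$ in $\Omega\cap K$ with $\|\alpha\|=c$ and $\operatorname{diam}f^n(\alpha)<c/2$ for all $n\le n_0$.*

**Proof.** Since $K\subset J^-$, the component $\Omega$ meets $W^u(p)$. Let $V$ be a component of $(\psi^u)^{-1}(\Omega)$. Then $V\ne\mathbb C$, because $p\notin\Omega$.

The domain $V$ is simply connected. Indeed, on a Jordan curve in $V$, the subharmonic function $G^+(\psi^u+v)$ vanishes for all small $v\in\mathbb C^2$. So it vanishes inside the curve, and $\psi^u$ maps the inside into $\operatorname{int}K^+$.

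Take a disk $B$ centered at a point of $\partial V$, so small that $\operatorname{diam}f^n\psi^u(B)<c/2$ for all $n\le n_0$. Let $V'$ be a component of $V\cap B$. It is bounded and simply connected, so $\partial V'$ is a nontrivial continuum. This continuum meets $B$, hence contains a nontrivial continuum $Y\subset B\cap\partial V$.

Now $\psi^u(Y)\subset\partial\Omega\cap J^-\subset J$, so $\|\psi^u(Y)\|>c$. Since $Y\subset\overline{V'}$, some path in $\psi^u(V')$ also has $\|\cdot\|>c$. Shorten it to get $\alpha$. $\square$

**Proposition 2.3.** *Only finitely many Fatou components meet $K$. They are exactly the components of the basins of attracting and semi-parabolic cycles. In particular, $\mathcal P$ is finite.*

**Proof.** We may assume $|b|<1$. Suppose that infinitely many components meet $K$. We claim that there are paths $X_j\subset K$, lying in pairwise distinct components, with $\|X_j\|=c$ and $\operatorname{diam}X_j\ge c/2$.

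If these components form infinitely many orbits, apply Lemma 2.2 to one component from each orbit and take suitable iterates of the paths. Otherwise one of them is wandering. Apply the lemma to it with $n_0\to\infty$: the times at which the diameter is at least $c/2$ then tend to $+\infty$. This proves the claim.

A Hausdorff limit $X$ of the $X_j$ is a nontrivial continuum in $K$ with $\|X\|\le c$. It cannot meet a Fatou component, since that component would contain infinitely many $X_j$. So $X\subset J$, a contradiction.

The components meeting $K$ are therefore finite in number, hence periodic, and Lemma 2.1 describes them. Conversely, attracting basins meet $K$. If a component of a semi-parabolic basin missed $K$, then $G^-$ would be positive and pluriharmonic on a copy of $\mathbb C^2$, hence constant. This contradicts $G^-\circ f=G^-/d$. $\square$

Whenever $\mathcal P$ is finite, we pass to an iterate and assume that **every point of $\mathcal P$ is fixed, with a multiplier equal to $1$**. From now on, *basin* means the basin of an attracting or semi-parabolic cycle.

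## 3. Local dynamics near a perturbed semi-parabolic point

No expansiveness is used in this section. Let $q$ be a fixed point of $f=f_0$ with multipliers $1$ and $\nu$, where $|\nu|<1$.

### 3.1. An invariant wedge

Take coordinates centered at $q$ in which $Df(q)$ is diagonal, and write $f_t(x,y)=(x_1,y_1)$. The equation $y_1=y$ defines a graph $y=\varphi(x,t)$, with $\varphi=\partial_x\varphi=0$ at the origin. By the Weierstrass preparation theorem, the function $x_1-x$ on this graph is a unit times a monic polynomial $A_t(x)$, where $A_0(x)=x^{k+1}$ and $k\ge1$.

Use $y-\varphi(x,t)$ as the new second coordinate. On the new axis $y=0$, the new $y_1$ equals $\varphi(x,t)-\varphi(x_1,t)$. This is $x_1-x$ times a function vanishing at the origin. After rescaling $x$ we obtain
$$x_1=x+u_1A_t(x)+u_2\,y,\qquad y_1=u_3\,y+u_4A_t(x),\tag{3.1}$$
where the $u_i$ are holomorphic in $(x,y,t)$ and $(u_1,u_2,u_3,u_4)=(1,0,\nu,0)$ at the origin.

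Put
$$U_R=\{|x|\le R,\ |y|\le R\},\qquad W_t=\{|y|\le|A_t(x)|\}.$$
Below, $R$ is small, and $t$ is small depending on $R$.

**Lemma 3.1.** *Fix $\theta>0$ and $|\nu|<\mu<1$. For small $R$ and $t$, and $(x,y)\in U_R$:*

- *(a) If $(x,y)\notin W_t$, then $|y_1|\le\mu|y|$.*
- *(b) If $(x,y)\in W_t$ and $A_t(x)=0$, then $(x,y)$ is fixed.*
- *(c) If $(x,y)\in W_t$ and $A_t(x)\neq0$, then $|y_1|<|A_t(x_1)|$. Along the segment from $x$ to $x_1$ we have $A_t\ne0$ and $|\arg(dx/A_t)|<\theta$.*

**Proof.** Parts (a) and (b) follow at once from (3.1). In case (c), with errors that tend to $0$ with $R$,
$$x_1-x=(1+o(1))A_t(x),\qquad |y_1|\le(|\nu|+o(1))|A_t(x)|.$$
Since $A_t'=o(1)$, we have $A_t=(1+o(1))A_t(x)$ along the segment. $\square$

### 3.2. Regular rays

After a substitution $t=s^N$, the distinct roots $z_1(s),\dots,z_l(s)$ of $A_t$ are holomorphic in $s$. For $I\subset\{1,\dots,l\}$, the function
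$$\sigma_I(s)=2\pi i\sum_{j\in I}\operatorname{Res}\Big(\frac{dx}{A_t},z_j(s)\Big)$$
is meromorphic at $s=0$. If it has a pole, its argument has a limit along each ray, and this limit lies in $\pi\mathbb Z$ for only finitely many rays.

Call a ray in the $t$-plane *regular* if none of these limits lies in $\pi\mathbb Z$. All but finitely many rays are regular. For a regular ray there are $M>0$ and $0<\theta<\pi/8$ such that, for small $t$ on the ray and every $I$,
$$|\sigma_I|\le M\quad\text{or}\quad\operatorname{dist}(\arg\sigma_I,\pi\mathbb Z)>2\theta.\tag{3.2}$$
This also holds at $t=0$, where the only residue is $0$.

Fix a regular ray. A broken line in $\{|x|\le R\}$ is *admissible* if $A_t\ne0$ and $|\arg(dx/A_t)|<\theta$ along it. Its *length* is $\ell=\int|dx/A_t|$. Note that $\int dx/A_t$ then has argument less than $\theta$ in absolute value, and modulus at least $\ell\cos\theta$.

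**Lemma 3.2.** *There is $L$ such that, for small $R$ and small $t$ on the ray:*

- *(a) no admissible broken line is closed;*
- *(b) an admissible broken line with both endpoints on $\{|x|=R\}$ has length at most $LR^{-k}$.*

**Proof.** (a) A closed admissible line contains a simple closed one. The integral of $dx/A_t$ over it equals $\pm\sigma_I$ for some $I$, and it is nonzero, so the line surrounds a root $z_j$. In the disk we have $|A_t(x)|\le(2R)^k|x-z_j|$. Hence the length is at least $2\pi(2R)^{-k}$. For small $R$ this contradicts (3.2).

(b) By (a), the line is simple. Join its endpoints radially to infinity. This gives a Jordan curve in the sphere, and $dx/A_t$ is holomorphic at infinity. So the integral over this curve is $\pm\sigma_I$ for some $I$.

For $|x|\ge R$ we have $|A_t(x)|\ge|x|^{k+1}/2$, so the two radial pieces contribute at most $4R^{-k}$ in modulus. Suppose $\ell>LR^{-k}$, with $L$ large in terms of $\theta$. Then the total integral has argument within $2\theta$ of $0$, and modulus greater than $M$ if $R$ is small. This again contradicts (3.2). $\square$

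**Proposition 3.3 (Trapping).** *Fix a regular ray and a small $R$.*

- *(a) Every point $z$ in the basin of $q$ has a neighborhood $V$ such that $f_t^n(V)\subset U_R$ for all $n\ge n_0$ and all small $t$ on the ray. Here $n_0$ does not depend on $t$.*
- *(b) For small $t$ on the ray, every recurrent point of $f_t$ whose forward orbit stays in $U_R$ is fixed.*

**Proof.** (a) The orbit $(x_n,y_n)$ of $z$ under $f_0$ enters $W_0$. Otherwise $y_n$ and $x_n^{k+1}$ would decay exponentially, and $z$ would lie on $W^{ss}(q)$. From then on the orbit stays in the interior of $W_0$, and $w_n=-1/(kx_n^k)$ satisfies $w_{n+1}-w_n\to1$.

Fix a large $n_0$, and take the segment from $1/(kR^k)$ to $w_{n_0}$. A branch of $x=(-kw)^{-1/k}$ maps it to a path in $\{|x|\le R\}$ from the circle $|x|=R$ to $x_{n_0}$. Along this path $dx/A_0=dw$ has argument less than $\theta/2$ in absolute value, and its length exceeds $2LR^{-k}$.

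Approximate the path by a broken line. For $z'$ near $z$ and $t$ small, we obtain an admissible line of length greater than $LR^{-k}$, from the circle to the first coordinate of $f_t^{n_0}(z')$. Moreover, $f_t^{n_0}(z')$ lies in the interior of $W_t$.

By Lemma 3.1, the first coordinates of the following iterates continue this admissible line as long as they remain in the disk. By Lemma 3.2(b), the line never returns to the circle. Since $|y|\le|A_t(x)|\le R$ along the orbit, the orbit stays in $U_R$.

(b) If the orbit never entered $W_t$, then $y_n\to0$. Recurrence would give $y_0=0$, so the point would lie in $W_t$ after all. Thus the orbit enters $W_t$ and stays there, and by recurrence the point itself lies in $W_t$.

If the point is not fixed, take $x_n$ very close to $x_0$. The broken line with vertices $x_n,x_1,x_2,\dots,x_n$ is then closed and admissible, contrary to Lemma 3.2(a). $\square$

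## 4. Global analysis of the Julia set

In Sections 4.1–4.3, $f$ is continuum-wise expansive on $J$ with constant $c$.

### 4.1. Shrinking along stable and unstable manifolds

Call a set $\Gamma\ni0$ of parameters *trapping* if the following holds. For every point $z$ in a basin of $f$ and every neighborhood $N$ of the corresponding cycle, there are a neighborhood $V$ of $z$ and an integer $n_0$ such that
$$f_t^n(V)\subset N\qquad\text{for all }n\ge n_0\text{ and all small }t\in\Gamma.$$
The set $\{0\}$ is trapping. For attracting cycles the condition is automatic. So by Propositions 2.3 and 3.3, all but finitely many rays are trapping. Let $p_t$ be the continuation of the saddle $p$.

**Lemma 4.1 (Shrinking).** *Let $\Gamma$ be trapping, let $Q\subset J\setminus\mathcal P$ be compact, and let $0<\varepsilon\le c$. For every small $r>0$, the following statements hold uniformly over all paths $\alpha$ in $W^u(p_t)$ contained in a ball $B(x,r)$ with $x\in Q$.*

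- *(a) For small $t\in\Gamma$, $\operatorname{diam}f_t^{-n}(\alpha)\le\varepsilon$ for all $n\ge0$.*
- *(b) For every $\varepsilon'>0$ there is $L$ such that, for small $t\in\Gamma$, $\operatorname{diam}f_t^{-n}(\alpha)\le\varepsilon'$ for all $n\ge L$.*

*For $t=0$, the same holds for paths in $W^s(p)$ and forward iterates.*

**Proof.** Take $r$ so small that the closed $r$-neighborhood of $Q$ contains no attracting or semi-parabolic periodic point of $f$.

If (a) fails, there are counterexamples $\alpha_j$ with $r_j\to0$ and $t_j\to0$. Backward iterates are equicontinuous along an unstable manifold. So we can shorten $\alpha_j$ until $\sup_{n\ge0}\operatorname{diam}f_{t_j}^{-n}(\alpha_j)=\varepsilon$. Choose $n_j$ at which the diameter is at least $\varepsilon/2$. Then $n_j\to\infty$, because $r_j\to0$.

If (a) holds and (b) fails, we get directly $t_j\to0$, $n_j\to\infty$ and paths $\alpha_j$ with $\operatorname{diam}f_{t_j}^{-n_j}(\alpha_j)>\varepsilon'$.

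In both cases, a Hausdorff limit $X$ of the paths $f_{t_j}^{-n_j}(\alpha_j)$ is a nontrivial continuum. By (F1) it lies in $K$, and $\|X\|\le\varepsilon$.

Suppose that $X$ contains a point $z$ of a basin. Points of the paths that converge to $z$ are trapped near the corresponding cycle after a bounded time. But at time $n_j$ they are within $r$ of $Q$, which is impossible. By Proposition 2.3 we conclude that $X\subset J$, a contradiction.

For stable paths the argument is the same, except that $X\subset J^+\cap K=J$ holds directly. $\square$

We always take $\varepsilon$ so small that orbits staying within $2\varepsilon$ of $p_t$ in forward or backward time lie in its local stable or unstable manifold. This has the following consequence.

> $(*)$ A domain in $\mathbb C$ which is mapped into $B(x,r)$, $x\in Q$, by the parametrization of $W^u(p_t)$ or of $W^s(p)$ is bounded.

Indeed, in the unstable case the backward iterates of the image have diameter at most $\varepsilon$, and one of their points tends to $p_t$. So one of these iterates lies in the local unstable manifold. The stable case is symmetric.

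### 4.2. The difference map

Define
$$\Delta:\mathbb C^2\to\mathbb C^2,\qquad\Delta(\zeta,\xi)=\psi^u(\zeta)-\psi^s(\xi).$$
Its zeros correspond to the homoclinic points of $p$, among which we count $p$ itself.

**Proposition 4.2.** *Let $Q,\varepsilon,r$ be as in Lemma 4.1, with $\Gamma=\{0\}$. There is $\eta>0$ with the following property. Suppose that $\psi^u(\zeta_0)$ and $\psi^s(\xi_0)$ lie within $\eta/2$ of a point $x\in Q$. Let $Z$ be the component of $\{|\Delta|<\eta\}$ containing $(\zeta_0,\xi_0)$. Then $\psi^u(\zeta),\psi^s(\xi)\in B(x,r)$ for all $(\zeta,\xi)\in Z$, and $\Delta:Z\to B(0,\eta)$ is a finite branched covering.*

**Proof.** We claim that $|\psi^u(\zeta)-x|<r/2$ on $Z$ if $\eta<r/2$ is small enough.

Otherwise there are $\eta_j\to0$ and points $x_j\in Q$, with paths $\alpha_j$ in $W^u(p)$ and $\beta_j$ in $W^s(p)$, such that $|\alpha_j-\beta_j|<\eta_j$. Here $\alpha_j$ starts within $\eta_j/2$ of $x_j$ and is stopped when it first reaches $\partial B(x_j,r/2)$.

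Along a subsequence, $\alpha_j$ and $\beta_j$ have a common Hausdorff limit $Y$, a nontrivial continuum in $J^-\cap J^+=J$. Apply Lemma 4.1 to $\alpha_j$ in backward time and to $\beta_j$ in forward time. This gives $\|Y\|\le\varepsilon$, a contradiction.

The claim gives the asserted inclusions. By $(*)$, both coordinate projections of $Z$ are bounded. A bounded component of $\Delta^{-1}(B(0,\eta))$ is mapped properly to $B(0,\eta)$. Finally, a proper holomorphic map between domains in $\mathbb C^2$ is a finite branched covering. $\square$

**Corollary 4.3.** $J=J^*$.

**Proof.** Let $x\in J\setminus\mathcal P$. Both $W^u(p)$ and $W^s(p)$ pass arbitrarily close to $x$, by (F2). The covering in Proposition 4.2 is surjective, so it takes the value $0$. Thus $B(x,r)$ contains a homoclinic point for every small $r$, and $x\in J^*$.

Now let $q\in\mathcal P$. The function $G^-$ vanishes at another point $z$ of $W^{ss}(q)\cong\mathbb C$. Otherwise it would be continuous, nonnegative and harmonic off one point, hence constant and equal to $0$. Then $z\in J\setminus\mathcal P\subset J^*$ and $f^n(z)\to q$. So $q\in J^*$. $\square$

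### 4.3. Transversality and domination

We now assume that $f$ is expansive on $J$, with constant $c$.

**Proposition 4.4.** *Let $Q\subset J\setminus\mathcal P$ be compact. There are a constant $C$ and a sequence $a_n\to0$ with the following property. Every homoclinic point $z\in Q$ is transverse, the projections associated with the splitting into the tangent lines $E^u(z)$ and $E^s(z)$ have norm at most $C$, and*
$$\|Df^{-n}|_{E^u(z)}\|\le a_n\le C\qquad(n\ge0).$$

**Proof.** Apply Proposition 4.2 with $x=z=\psi^u(\zeta_0)=\psi^s(\xi_0)$. We first note:

> Two homoclinic points that are joined inside $B(z,r)$ both by a path in $W^u(p)$ and by a path in $W^s(p)$ are equal.

Indeed, they lie in $J$, and by Lemma 4.1 their orbits stay within $\varepsilon\le c$ of each other. In particular, $(\zeta_0,\xi_0)$ is the only zero of $\Delta$ in $Z$.

Suppose that $z$ is a tangency. We split it as in [BLS, Lemma 6.4]. The intersection is isolated, so in local coordinates the stable and unstable disks through $z$ are $\{y=0\}$ and $\{y=x^m\}$, with $m\ge2$.

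Apply the inclination lemma to a stable disk through a transverse homoclinic point other than $p$. It gives disks $\{y=h_j(x)\}$ in $W^s(p)$ that converge to $\{y=0\}$ and are disjoint from it. Write $h_j=k_j^m$, with $k_j\to0$ and $k_j$ nowhere zero.

By Rouché's theorem, for each $m$-th root of unity $\omega$, the equation $x=\omega k_j(x)$ has a solution near $0$. These $m$ solutions are distinct. They give distinct homoclinic points on one small stable disk and one small unstable disk, contrary to the statement above.

So the zero is simple, and $\Delta:Z\to B(0,\eta)$ is biholomorphic. Let $v\mapsto(\zeta(v),\xi(v))$ be its inverse, and put $\Phi^u(v)=\psi^u(\zeta(v))$ and $\Phi^s(v)=\psi^s(\xi(v))$. Since $\Phi^u(v)-\Phi^s(v)=v$, the derivative $D\Phi^u(0)$ is the projection $\pi^u$ onto $E^u(z)$ along $E^s(z)$. The Schwarz lemma gives
$$\|Df^{-n}(z)\,\pi^u\|\le\eta^{-1}\operatorname{diam}f^{-n}\big(\Phi^u(B(0,\eta))\big).$$
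By Lemma 4.1, the right side is bounded and tends to $0$, uniformly in $z$. $\square$

**Proof of Theorem 1.1, necessity.** Condition (a) is part of Proposition 2.3. For (b), we show that there are $c_1>0$ and $\kappa>|b|^{1/2}$ such that
$$\|Df^n|_{E^u(z)}\|\ge c_1\kappa^n\qquad\text{for every homoclinic point }z\text{ and all }n\ge0.\tag{4.1}$$
If $\mathcal P=\emptyset$, this follows from Proposition 4.4 with $Q=J$, and we can take $\kappa>1$.

Otherwise $|b|<1$, and we choose $|b|<\mu<\kappa<1$ with $\kappa^2>|b|$. Near each $q\in\mathcal P$, use the maximum norm in an eigenbasis of $Df(q)$. Call a vector *central* if its neutral coordinate is at least as large as its stable coordinate. In a small open neighborhood $N$ of $\mathcal P$, with $p\notin\overline N$:

- central vectors are mapped to central vectors, and their norm is multiplied by at least $\kappa$;
- a vector whose image is not central has its norm multiplied by at most $\mu$.

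Apply Proposition 4.4 to $Q=J\setminus N$. The constants below do not depend on the orbit.

Consider a *passage* $z_0,\dots,z_m$ of a homoclinic orbit, meaning that $z_0,z_m\in Q$ and the other points lie in $N$. Let $e^s,e^u$ be unit stable and unstable vectors at $z_0$. We have $|Df^me^u|\ge1/C$. The angles at both ends are bounded below and the Jacobian is $b$, so
$$|Df^me^s|\le C'|b|^m.\tag{4.2}$$

If neither $Df^ie^s$ nor $Df^ie^u$ is central at a time $i<m$, then $\|Df^i(z_0)\|\le C'\mu^i$. On the other hand, central vectors show that $\|Df^i(z_0)\|\ge\kappa^i/C'$. So there is a fixed time $i_0$ at which one of the two vectors is central, provided $m>i_0$. If it is the image of $e^s$, then $|Df^me^s|\ge\kappa^m/C''$, and (4.2) bounds $m$.

Hence in every long passage $E^u$ is central from time $i_0$ on. It follows that (4.1) holds along every part of every passage.

A general orbit segment either lies in a passage or contains a last point in $Q$. Up to that point, vectors in $E^u$ shrink by at most the factor $C$, by Proposition 4.4. After that point, the segment lies in a passage. This proves (4.1).

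Homoclinic points are dense in $J$ by Corollary 4.3. So $\|Df^n\|\ge c_1\kappa^n$ on $J$, and the ratio of the smaller to the larger singular value of $Df^n$ is at most $c_1^{-2}(|b|/\kappa^2)^n$. Uniform exponential decay of this ratio is equivalent to a dominated splitting [BG, Theorem A]. This proves (b).

Since $|b|\le1$, the dominated bundle $E^s$ is uniformly contracted, and vectors outside $E^c$ grow exponentially in backward time. Hence $E^u=E^c$ at homoclinic points. Condition (c) now follows from Proposition 4.4, by density and the continuity of $E^c$. $\square$

### 4.4. Horizontal cones and the converse

Suppose that $J$ has a dominated splitting. Take an adapted metric, and extend $E^s$ continuously to a small neighborhood $\mathcal N$ of $J$. Call a vector *horizontal* if it lies outside a thin open cone around $E^s$.

On $\mathcal N$, for $f$ and all nearby maps, horizontal vectors are mapped to horizontal vectors. Non-horizontal vectors are expanded by the inverse map by a definite factor. The same statements hold for chords joining nearby points of $\mathcal N$.

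Two distinct points of $W^{ss}(q)$, $q\in\mathcal P$, have a non-horizontal chord after many iterates. So if their orbits stay close to each other in $\mathcal N$, their chord is never horizontal.

**Proof of Theorem 1.1, sufficiency.** Assume (a), (b) and (c), and suppose that $f$ is not expansive on $J$. Take distinct $x^j,y^j\in J$ whose chords $d_n=f^n(y^j)-f^n(x^j)$ satisfy $\delta_j=\sup_n|d_n|\to0$. After a shift of time, $|d_0|\ge\delta_j/2$. All $d_n$ are horizontal, since otherwise they would grow exponentially in backward time. Hence their limiting directions, as $j\to\infty$, lie in $E^c$.

Fix an open neighborhood $N$ of $\mathcal P$ and $\varepsilon>0$, so small that every forward orbit staying within $2\varepsilon$ of $N$ converges to a point of $\mathcal P$. By (c), there is $L$ with $\|Df^{-n}|_{E^c}\|<1/4$ on $J\setminus N$ for all $n\ge L$.

If $f^n(x^j)\notin N$ for a fixed $n\ge L$ and infinitely many $j$, then $|d_n|>3|d_0|>\delta_j$ for large such $j$. This is impossible, and it finishes the proof if $\mathcal P=\emptyset$. In general, the first time $m=m_j\ge L$ with $f^m(x^j)\notin N$ tends to infinity. It is finite for large $j$, for otherwise both points would lie on a strong stable manifold and have horizontal chords.

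We will show that $|d_L|=o(|d_m|)$. This is a contradiction, because $|d_L|$ is comparable to $|d_0|$ and $|d_m|\le2|d_0|$.

Consider the complex line through $f^L(x^j)$ and $f^L(y^j)$. Let $D_j$ be the open set of its points whose iterates stay less than $\varepsilon$ from the corresponding iterates of $f^L(x^j)$, for times $0,\dots,m-L$. Chords of $D_j$ remain horizontal during this time. Therefore $F_j=\pi\circ f^{m-L}$ is injective on $D_j$, where $\pi$ is the linear projection along $E^s(f^mx^j)$.

We claim that $F_j(D_j)$ contains a disk of fixed radius $\rho$ centered at $\pi(f^mx^j)$, and that the preimage of this disk has diameter tending to $0$. The Schwarz lemma for $F_j^{-1}$ then gives $|d_L|=o(|d_m|)$.

To prove the claim, lift radial segments of length $\rho$ by $F_j$. Their iterates at time $m$ have diameter $O(\rho)$. If the first assertion fails, then for some $\rho_j\to0$ a lift reaches $\partial D_j$. One of its iterates then has diameter at least $\varepsilon$, at a time whose distance to $m$ tends to infinity. If the second assertion fails, some lift has diameter bounded below at time $L$.

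In both cases we obtain in the limit a nontrivial continuum $X$ with horizontal chords, whose forward iterates stay within $\varepsilon$ of $\overline N$. The points of $X$ converge to $\mathcal P$, and they cannot all lie on a strong stable manifold. So $X$ meets a semi-parabolic basin. The approximating points are then trapped arbitrarily near $\mathcal P$ after a bounded time. But at time $m$ they lie within $O(\rho)$ of a point outside $N$. For small $\rho$ this is a contradiction.

Finally, when $\mathcal P=\emptyset$, conditions (b) and (c) say exactly that $J$ is a hyperbolic set. $\square$

**Proof of Corollary 1.2.** Expansiveness is preserved by conjugacy, so the first assertion follows from Theorem 1.1. In the second case $J$ is also totally disconnected. By Lemma 2.2 and Proposition 2.3, $\mathcal P$ is then empty. $\square$

## 5. Continuity and hyperbolicity

### 5.1. Continuity of $J$

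**Proposition 5.1.** *Let $f$ be continuum-wise expansive on $J$, and let $\Gamma$ be trapping. Then $J_t\to J$ as $t\to0$ in $\Gamma$.*

**Proof.** Saddle points persist and $J=J^*$. So every point of $J$ is a limit of points of $J_t$.

Conversely, a cluster point $z$ of the sets $J_t$ lies in $K$. If $z$ were in a basin, trapping would put a fixed neighborhood of $z$ in $K^+(f_t)$ for small $t\in\Gamma$. This neighborhood would miss $J_t$. Hence $z\in J$, by Proposition 2.3. $\square$

### 5.2. Unstable disks and continuity of $J^+$

From now on $f$ is expansive on $J$, and we use the cones of Section 4.4.

**Lemma 5.2.** *Let $\Gamma,Q,\varepsilon,r$ be as in Lemma 4.1, with $\varepsilon$ and $r$ small. There is $\rho>0$ with the following property. For small $t\in\Gamma$, let $z$ be a homoclinic point of $p_t$ within $r/2$ of a point $x\in Q$. Then $z$ is the center of a graph over a disk of radius $\rho$ in $E^c(x)$. This graph is contained in $W^u(p_t)\cap B(x,r)$ and has horizontal tangents.*

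**Proof.** Let $D$ be the component through $z$ of $W^u(p_t)\cap B(x,r)$, in the topology of the parametrization. The orbit of $z$ lies in $J_t$, which is close to $J$ by Proposition 5.1. By Lemma 4.1, all backward iterates of $D$ therefore lie in $\mathcal N$.

Tangent vectors to $D$ shrink in backward time, so they are horizontal. Thus the projection of $D$ to $E^c(x)$ along $E^s(x)$ is an immersion with uniformly bounded slope. By $(*)$, $D$ is properly embedded in the ball. Radial segments of a fixed length $\rho$ can therefore be lifted, and their lifts form the graph. $\square$

**Proof of Theorem 1.3.** In view of Proposition 2.3 and Corollary 4.3, it remains to consider an expansive $f$ with $|b|<1$. Suppose that $z\in\operatorname{int}K^+$ lies in no basin. Its limit set $\omega(z)$ lies in $K$ and avoids the basins, so it is contained in $J$. By (F4), it is not contained in $\mathcal P$. Choose $x\in\omega(z)\setminus\mathcal P$.

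Replacing $z$ by an iterate, we may assume that $z$ is very close to $x$ and that its forward orbit stays very close to $J$. By the strong stable manifold theorem [HPS], every point whose forward orbit stays near $J$ lies on a disk of fixed size which is almost tangent to $E^s$ and is contracted exponentially. These disks form a lamination.

Take $z'$ very close to $z$ and off the strong stable disk of $z$. By normality, the forward orbits of $z$ and $z'$ stay very close. Their strong stable disks cross an unstable disk from Lemma 5.2, centered very near $x$, at distinct points $w$ and $w'$.

These two points lie in $K$. They are asymptotic to $z$ and $z'$, so they lie in no basin. Hence $w,w'\in J$. Their forward orbits stay within $c$ of each other by construction, and so do their backward orbits, by Lemma 4.1. This contradicts expansiveness. $\square$

**Proof of Theorem 1.4.** All but finitely many rays are trapping, so the assertion about $J$ is Proposition 5.1.

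Let $f$ be expansive. Compact pieces of $W^s(p_t)\subset J_t^+$ vary continuously, and $W^s(p)$ is dense in $J^+$. So every point of $J^+$ is a limit of points of $J_t^+$. A finite cluster point of the sets $J_t^+$ lies in $K^+$, and by trapping it lies in no basin. By Theorem 1.3, it lies in $J^+$. $\square$

### 5.3. Hyperbolicity of the perturbations

**Proof of Theorem 1.5.** Hyperbolicity is an open condition, so we may assume that $\mathcal P\ne\emptyset$.

After the substitution $t=s^N$, each fixed point of $f_t$ near $\mathcal P$ has a multiplier which is holomorphic in $s$ and equals $1$ at $s=0$. It is not constant, because the family unfolds $\mathcal P$. Hence on all but finitely many rays, these multipliers have modulus different from $1$ for small $t\ne0$. Fix such a ray which is also regular at every point of $\mathcal P$.

By Proposition 5.1 and the cone fields, $J_t$ has a dominated splitting $E^s\oplus E^c$ for small $t$ on the ray, with $E^s$ uniformly contracted. We show that $E^c$ is uniformly expanded over $J^*(f_t)$.

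Choose an open neighborhood $N$ of $\mathcal P$ so small that Proposition 3.3(b) applies to all orbits staying in $\overline N$. Put $Q=J\setminus N$. For small $t$, every point of $J_t\setminus\overline N$ lies within $r/2$ of $Q$.

Apply the Schwarz lemma to the backward iterates of the disks in Lemma 5.2, using Lemma 4.1(b). We get an integer $L$ such that, for small $t$ on the ray,
$$\|Df_t^{-n}|_{E^c(z)}\|\le\tfrac12\qquad\text{for all }n\ge L\tag{5.1}$$
at every homoclinic point $z\notin\overline N$. By density, (5.1) holds on all of $J^*(f_t)\setminus\overline N$.

Let $\mathfrak m$ be an ergodic probability measure on $J^*(f_t)$, with $t\neq0$. There are two cases.

- Suppose that $\mathfrak m$ gives mass $\beta>0$ to the complement of $\overline N$. A typical backward orbit visits this complement with frequency $\beta$. Applying (5.1) at every $L$-th visit shows that the exponent along $E^c$ is at least $(\beta\log2)/L>0$.
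- Suppose that $\mathfrak m$ is carried by $\overline N$. By Poincaré recurrence and Proposition 3.3(b), it is concentrated at a fixed point near $\mathcal P$. This point is not neutral, and it is not attracting because it lies in $J_t$. So the exponent along $E^c$ is again positive.

The continuous function $\log\|Df_t|_{E^c}\|$ thus has positive integral for every invariant measure on $J^*(f_t)$. It follows that $E^c$ is uniformly expanded, so $J^*(f_t)$ is a hyperbolic set. By a theorem of Dujardin [D], a Hénon map for which $J^*$ is a hyperbolic set is hyperbolic. $\square$

**Proof of Corollary 1.6.** We need a family that unfolds $\mathcal P$ and has constant Jacobian. Keep the $a_i$, and replace each $p_i(x)$ by
$$(1-t)\,p_i(x)+t\,(x^{d_i}-R^{d_i}),\qquad t\in\mathbb C,$$
with $R$ large. For $t=1$, a periodic orbit is a periodic solution of
$$x_{n+1}=x_n^{d_n}-R^{d_n}+a_nx_{n-1},$$
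where the coefficients $d_n,a_n$ are repeated cyclically.

Looking at the largest $|x_n|$ gives $|x_n|\le2R$ for all $n$. The equation then gives $|x_n|\ge R/2$ for all $n$. Thus $|d_nx_n^{d_n-1}|>1+|a_n|$, and the linearized equation has no nonzero periodic solution. So all fixed points of every iterate of $f_1$ are simple.

The set of parameters $t$ for which $f_t^m$ has a multiple fixed point is algebraic and does not contain $1$, so it is finite. Hence the family unfolds $\mathcal P$, and Theorems 1.4 and 1.5 apply. $\square$
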